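# Packing Boxes into Points in Four and Five Dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the problem of choosing a maximum weight subset of $n$ axis-parallel boxes in $\mathbb R^d$ so that no input point is covered more often than its capacity allows. Polylogarithmic approximations are known for $d\le 3$, and Ene, Har-Peled and Raichel left $d=4$ open. For arbitrary weights and capacities, we give an $n^{O(1/\log\log n)}$-approximation for $d=4$ and an $n^{o(1)}$-approximation for $d=5$. For $d\ge6$ a polynomial factor is NP-hard, so five is the last dimension with a subpolynomial approximation unless $\mathsf P=\mathsf{NP}$. The algorithms rest on a new coloring theorem: graphs of Dushnik–Miller dimension at most five have chromatic number $n^{o(1)}$.

## 1 Introduction

**Motivation and examples.** An activity that disturbs a box-shaped part of space for an interval of time is a box in $\mathbb R^4$. Suppose that certain places, at certain moments, tolerate only a limited number of disturbances. Selecting the most valuable activities is then an instance of the following problem.

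**Problem 1.1** (PackBoxesInPnts)**.** The input is a set of $n$ weighted axis-parallel boxes in $\mathbb R^d$ and a set of points with integer capacities. Find a maximum weight subset of the boxes that covers each point at most its capacity many times.

Ene, Har-Peled and Raichel [EHR] gave an $O(\log n)$-approximation for $d=2$ and an $O(\log^3n)$-approximation for $d=3$. Their method needs boxes through a common point to have small union complexity, and this fails for $d=4$. They single out that case as an open problem.

### Modeling

Write $u\vee v$ for the coordinatewise maximum, and $u<v$ if $u$ is smaller in every coordinate. For a finite set $X\subset\mathbb R^d$, the *shallow graph* $\mathsf G_k(X)$ joins $u$ and $v$ if at most $k$ points $z\in X$ satisfy $z\le u\vee v$. The graph $\mathsf G_2(X)$ is the Delaunay graph of $X$ with respect to orthants. Every graph whose incidence poset has Dushnik–Miller dimension at most $d$ is a subgraph of such a graph. Problem 1.1 reduces to finding large independent sets in shallow graphs.

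### Our results

- **Main result.** Problem 1.1 has a randomized polynomial time $n^{O(1/\log\log n)}$-approximation for $d=4$, and an $n^{o(1)}$-approximation for $d=5$. Both hold relative to the natural LP (Theorem 5.1).
- **Dual problem.** The same ratios hold for packing points into capacitated orthants in $\mathbb R^4$ and $\mathbb R^5$. This includes packing points into planar rectangles, with no capacity violated (Corollary 5.2).
- **Coloring.** Graphs of dimension four have chromatic number $n^{O(1/\log\log n)}$, and graphs of dimension five have chromatic number $n^{o(1)}$. The same bounds hold for conflict-free coloring with respect to orthants (Corollary 5.3).
- **Hardness.** The dimension bound cannot be raised. For $d\ge6$, an $n^{1/102}$-approximation is NP-hard (Theorem 6.2).

**Main technical contribution.** We describe a point set by the entropies of its cells in a family of grids. We then sample digit prefixes of the coordinates. This removes every edge except those near which all coordinates keep producing entropy at every scale. What remains is to show that such edges use few scales. In four dimensions this follows from a bounded variation property of mutual information. In five dimensions we pass to a limit and prove a rectifiability statement.

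**Previous work.** Shallow graphs with $k=2$ are planar for $d=3$ [Sch], and have unbounded chromatic number for $d=4$ [TW]. Chan [Cha] connected their coloring to discrete independent set. His bounds for orthants are about $n^{0.613}$ for $d=4$ and $n^{0.826}$ for $d=5$.

Points of the form $(x,-x,y,-y)$ give the much studied rectangle Delaunay graphs [ELRS, AEGR, Cha]. The closest earlier result is due to Keller [Kel], who recently colored these graphs with $n^{O(1/\log\log n)}$ colors and approximated the associated unit capacity problem within that factor. Her recursion works with the rows and columns of a planar grid. Our four-dimensional theorem extends her bound to four unrelated orders, by a different proof. Working with the extreme points of grid cells comes from [AEGR, Cha]. Keller's proof also tracks the survival of edges through many random choices.

Tomon [Tom] found rectangle Delaunay graphs with independence number $n2^{-\Omega(\sqrt{\log n})}$. Hence the LP has integrality gap $2^{\Omega(\sqrt{\log n})}$ already for $d=4$.

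**Organization.** Section 2 contains the reduction and the tools. Sections 3 and 4 treat four and five dimensions. Applications are in Section 5, hardness is in Section 6, and Section 7 concludes.

## 2 Preliminaries

Logarithms are base two and $n$ is sufficiently large. Put $L=\lceil\log n\rceil$ and $k=L^2$. Guarantees of randomized algorithms are in expectation. A *chain* is a set that is totally ordered by $\le$. Every bounded chain lies on a rectifiable curve.

### 2.1 LP relaxation and the rounding scheme

The LP has a variable $x_B\in[0,1]$ for each box $B$. It maximizes $\sum_B w_Bx_B$, subject to $\sum_{B\ni z}x_B$ being at most the capacity of $z$ for every point $z$. Let $\mathrm{opt}_{LP}$ be its value.

**Lemma 2.1.** *Suppose that, for every $X\subset\mathbb R^d$ with $|X|\le n$, one can compute an independent set of $\mathsf G_k(X)$ of size $|X|/\Phi$. Then one can compute a feasible packing of weight $\Omega\big(\mathrm{opt}_{LP}/(\Phi^{2^d}\log^{d+1}n)\big)$.*

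*Proof.* Delete the boxes that contain a point of capacity zero. Every remaining weight is then at most $\mathrm{opt}_{LP}$. Among points that lie in the same boxes, keep one of least capacity. At most $(4n+1)^d$ points remain.

Sample each box with probability $x_B/2$. By Chernoff's inequality, with probability at least $1-1/(4n)$ no point is covered more than $\max(k,\text{its capacity})$ times. If this fails, discard the sample. The expected weight is still at least $\mathrm{opt}_{LP}/4$. Call a point *light* if at most $k$ sampled boxes contain it. Any subset of the sample in which no two boxes share a light point is feasible.

At a loss of $O(\log n)$, assume that all weights agree within a factor of two. As in [EHR], build a $d$-layer interval tree and keep the best choice of one level per layer. At a further loss of $O(\log^d n)$, the boxes form groups such that boxes in different groups are disjoint and each group has a common point.

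Fix a group and put the origin at its common point. For each of the $2^d$ closed orthants, represent a box by the negated vector of its extents into that orthant. Two boxes that share a light point in this orthant are adjacent in the shallow graph of these vectors. Apply the hypothesis to the $2^d$ orthants in turn. ∎

### 2.2 Basic tools

**Splitting the coordinates.** Break ties in each coordinate, which can only add edges. Classify an edge $vv'$ by the partition of the coordinates into those where $v$ is larger and those where $v'$ is larger. We treat the $O(1)$ classes in turn, each inside the set left by the previous one.

Suppose $v'$ is larger only in a fixed set of at most one coordinate. For a given $v$ there are at most $k$ such neighbors $v'$, since the orthant of the highest one contains them all. Such a class costs only a factor $O(k)$.

For $d\in\{4,5\}$, every other partition has a part of size two. Call its coordinates $1,2$ the *left* coordinates and negate them. Call the others the *right* coordinates. The edges of the class become *arcs* $v\to v'$, where $v<v'$ and

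$$\text{at most $k$ points are $\ge v$ on the left and $\le v'$ on the right.}\tag{1}$$

It remains to find a large set that spans no arc.

**Cells and entropy.** Let $m$ be the largest power of two not exceeding $L^{1/12}$. Put $g=\lceil L/m\rceil$ and $\zeta=m^{-5}$. Replace coordinates by ranks, written with $m$ digits of $g$ bits each.

A *scale vector* is an element $\sigma\in\{0,\dots,m\}^d$. Two points lie in the same *$\sigma$-cell* if, for each $i$, they share the first $\sigma_i$ digits of coordinate $i$. We write $\sigma=(p,s)$, where the left vector $p$ and the right vector $s$ are padded with zeros. The vector $[i{:}x]$ has $x$ in position $i$ and zeros elsewhere. The vector $u^{-i}$ is $u$ with entry $i$ set to zero.

For a set $Y$, let $H(\sigma)$ be the entropy of the $\sigma$-cell of a uniformly random point of $Y$, divided by $g$. Commas inside $H$ denote $\vee$, and $H(\sigma'\mid\sigma)=H(\sigma',\sigma)-H(\sigma)$. Then

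$$0\le H(\sigma'\mid\sigma)\le\sum_i(\sigma'_i-\sigma_i)_+,\qquad H(\sigma'\mid\sigma)\text{ is nonincreasing in }\sigma.\tag{2}$$

The *$i$th defect* of $u$ given $y$ is $\delta_i(u\mid y)=H([i{:}u_i]\mid u^{-i},y)$. For a left (right) vector, only left (right) indices $i$ are considered.

The *type* of an arc is the vector $\sigma$ in which $\sigma_i$ is the first digit where its endpoints differ in coordinate $i$.

**Lemma 2.2.** *One can compute $Y\subseteq X$ with $|Y|\ge2^{-g}|X|$, and a number $R$ with $\log(3R)\le\zeta g$, such that the following hold. Here $S$ is the set of types of the arcs inside $Y$.*

*(A) Every nonempty $\sigma$-cell of $Y$ has size within a factor $R$ of $|Y|2^{-gH(\sigma)}$.*

*(B) If $(p,s)\in S$, then every left vector has a defect at most $\zeta$ given $s$, and every right vector has a defect at most $\zeta$ given $p$.*

*(C) No two types in $S$ have $p<p'$ on the left, and no two have $s<s'$ on the right.*

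*Proof.* Let $P=(m+1)^d$. For each point and each left vector $p$, record the length of the longest chain in the right coordinates that ends at the point and stays in its $p$-cell. For each right vector $s$, record the length of the longest chain in the left coordinates that starts at the point and stays in its $s$-cell. Truncate all lengths at $k+1$, and let $X_0$ be a largest class of points with equal records.

Suppose an arc $v\to v'$ inside $X_0$ has type $(p,s)$. The whole $p$-cell of $v'$ is above $v$ on the left. By (1), the length recorded by $v'$ for $p$ is at most $k$. All points of $X_0$ record this same length, so every $p$-cell of $X_0$ is an antichain on the right. Symmetrically, every $s$-cell is an antichain on the left. If $p'<p$, then $v$ and $v'$ lie in one $p'$-cell, so $p'$ is not the left part of a type. The same holds on the right, which proves (C).

For (A) we use a standard uniformization (compare [ANSTV]). Classify the points of $X_0$ by the values $\lfloor\log(\text{size of their $\sigma$-cell in }X_0)\rfloor$ for all $\sigma$. There are at most $\Lambda=(L+1)^P$ classes. Let $X_1$ be a largest one, with values $j_\sigma$. Repeatedly delete any $\sigma$-cell that has fewer than $2^{j_\sigma}/(2P\Lambda)$ remaining points. At most $|X_0|2^{-j_\sigma}$ of the $\sigma$-cells meet $X_1$, so at most half of $X_1$ is deleted. In the remaining set $Y$, any two nonempty $\sigma$-cells have sizes within a factor $R=4P\Lambda$. This gives (A). Both $\log R$ and $\log(|X|/|Y|)$ are $O(m^5\log L)$, while $g\ge m^{11}$.

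For (B), a finite set $A\subset\mathbb Z^r$ with no pair $a<a'$ is no larger than the total size of its $r$ projections along the axes [EMPR]. Indeed, for $i=1,\dots,r$ in turn, delete the lowest remaining point on each line parallel to axis $i$. From a survivor one could descend along axes $r,\dots,1$ to a strictly smaller point, so nothing survives.

Let $N(\cdot)$ count nonempty cells, and let $u$ be a right vector. Applying this bound inside each $p$-cell gives $N(u,p)\le\sum_iN(u^{-i},p)$. By (A),
$$gH(u,p)\le\log N(u,p)\le\log(3R)+g\max_iH(u^{-i},p).$$
The left side is treated in the same way. ∎

The next lemma uses only (2), so it also applies to real scale vectors. Fix coordinates $i,j$ and a rectangle $Q=[0,Q_i]\times[0,Q_j]$ of scale vectors supported on them. Call $y$ *flat* if every $q\in Q$ has $\min(\delta_i(q\mid y),\delta_j(q\mid y))\le\zeta$. Any vector above a flat vector is flat. For a rectangle $A\subseteq Q$ with corners $q\le q'$, put
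$$\mu_y(A)=H([i{:}q'_i]\mid q,y)+H([j{:}q'_j]\mid q,y)-H(q'\mid q,y).$$
This conditional mutual information is nonnegative and additive over rectangles.

**Lemma 2.3.** *Let $y,y_1,\dots,y_N$ be flat.*

*(A) $\ \mu_y(A)\le\min\big(H([i{:}q'_i]\mid q,y),\,H([j{:}q'_j]\mid q,y)\big)\le\mu_y(A)+\zeta$.*

*(B) If the lower right corner of $A$ is the upper left corner of $A'$, then $\min(\mu_y(A),\mu_y(A'))\le\zeta$.*

*(C) For every partition of $Q$ into $T$ rectangles,*
$$\sum_A\max_l\mu_{y_l}(A)\le Q_i+\sum_{l<N}\|y_{l+1}-y_l\|_1+NT\zeta .$$

*Proof.* (A) The difference $H([i{:}q'_i]\mid q,y)-\mu_y(A)$ equals $H([i{:}q'_i]\mid q,[j{:}q'_j],y)$. This lies between $0$ and $\delta_i(q'\mid y)$. The same holds with $i$ and $j$ exchanged.

(B) Let $q$ be the common corner. By (A) and (2), $\mu_y(A)\le\delta_i(q\mid y)$ and $\mu_y(A')\le\delta_j(q\mid y)$.

(C) Let $z=y_l\vee y_{l+1}$. The minimum in (A) is nonincreasing in $y$. So $\mu_z(A)$ exceeds each of $\mu_{y_l}(A)$ and $\mu_{y_{l+1}}(A)$ by at most $\zeta$, and
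$$(\mu_{y_{l+1}}(A)-\mu_{y_l}(A))_+\le\mu_{y_{l+1}}(A)-\mu_z(A)+\zeta .$$
We have $\mu_y(Q)=H([i{:}Q_i]\mid y)-H([i{:}Q_i]\mid[j{:}Q_j],y)$. Hence $\mu_{y_1}(Q)\le Q_i$, and $\mu_{y_{l+1}}(Q)-\mu_z(Q)\le H(z\mid y_{l+1})\le\|y_{l+1}-y_l\|_1$. Now sum over $A$ and $l$. ∎

## 3 Independent sets in four dimensions

### 3.1 The algorithm

The algorithm is the same for $d=4$ and $d=5$. It takes the set $Y$ of Lemma 2.2 and chooses *rates* $r_i(x)\ge0$ for $1\le x\le m$. Their *cost* is $\|r\|=\sum_{i,x}r_i(x)$.

In coordinate $i$, every prefix of $x$ digits is kept independently with probability $2^{-gr_i(x)}$. A point is *selected* if all of its prefixes are kept. The output consists of the selected points that have no arc to a selected point.

The rates *handle* a type $\sigma$ if, for some $i$ and some $x\ge\sigma_i$,
$$r_i(\sigma_i)+\dots+r_i(x)\ge H([i{:}x]\mid\sigma)+7.\tag{3}$$

**Lemma 3.1.** *If the rates handle every type in $S$, then the output has expected size at least $|Y|2^{-g\|r\|}/2$.*

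*Proof.* A point $v$ is selected with probability $2^{-g\|r\|}$. Condition on this event, and fix a type $\sigma$ together with $i$ and $x$ as in (3).

The heads of the arcs of type $\sigma$ leaving $v$ lie in the $(\sigma-\mathbf 1)$-cell of $v$. By Lemma 2.2(A) and (2), they have at most $R^22^{g(H([i:x]\mid\sigma)+5)}$ distinct prefixes of length $x$ in coordinate $i$. Each such prefix differs from that of $v$ in digit $\sigma_i$. So all its initial segments are kept with conditional probability at most $2^{-g(r_i(\sigma_i)+\dots+r_i(x))}$.

Summing over all types, $v$ has an arc to a selected point with probability at most $m^5R^22^{-2g}\le1/2$. ∎

### 3.2 Analysis

**Lemma 3.2.** *For $d=4$, one can compute rates of cost $O(m/\log m)$ that handle every type.*

*Proof.* By Lemma 2.2(C), the right parts $s$ of the types lie on a decreasing staircase. So there are at most $2m$ of them, and they can be listed with total $\ell_1$ length at most $2m$. Each is flat for the left coordinates. For a unit square $A\subset[0,m]^2$, put $M(A)=\max_s\mu_s(A)$. By Lemma 2.3(C), the total mass of $M$ is at most $4m$.

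The left parts also lie on a staircase, which runs from $(0,m)$ to $(m,0)$ in $2m$ unit steps. Halve this path recursively to get a binary tree of subpaths, of depth $D=\log(2m)$. For a subpath $J$, let $A_J$ be its bounding rectangle and let $E(J)=\max_s\mu_s(A_J)$. Leaves have $E(J)=0$.

Let $J',J''$ be the halves of $J$, and let $N(J)$ be the $M$-mass of $A_J\setminus(A_{J'}\cup A_{J''})$. By Lemma 2.3(B),
$$E(J)\le N(J)+\max(E(J'),E(J''))+\zeta .$$
Summing over the internal nodes and telescoping gives
$$\sum_J\min(E(J'),E(J''))\le\sum_J\big(E(J')+E(J'')-E(J)+N(J)+\zeta\big)\le5m.\tag{4}$$

Define $c(J)=8$ for leaves, and $c(J)=\min(E(J)+8,\ c(J')+c(J''))$ otherwise. The value $C$ at the root is the least total of $E(J)+8$ over partitions of the path into nodes of the tree.

Take an optimal partition. For each of its parts $J$, with $(x_1,x_2)$ the upper right corner of $A_J$, add $E(J)+8$ to both $r_1(x_1)$ and $r_2(x_2)$. Consider a type $\sigma=(p,s)$ with $p\in J$. Lemma 2.3(A), applied to the rectangle from $p$ to $(x_1,x_2)$, gives $\min_iH([i{:}x_i]\mid\sigma)\le E(J)+1$. So every type is handled, at cost at most $2C$.

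To bound $C$, send a flow $f$ of value $C$ down from the root, splitting it at $J$ in the ratio $c(J'):c(J'')$. Then $f(J)\le c(J)\le E(J)+8$. By (4), $\sum_J\min(f(J'),f(J''))\le21m$.

The distribution $f/C$ on the leaves has entropy at least $\log(C/8)$. A split in proportions $q$ and $1-q$ has entropy at most $1/2+2\min(q,1-q)$. The chain rule therefore gives
$$C\log(C/8)\le CD/2+42m .$$
So either $C\le m^{3/4}$ or $C=O(m/\log m)$. ∎

### 3.3 The result

We have $mg=O(\log n)$ and $\log m=\Theta(\log\log n)$. Lemmas 2.2, 3.1 and 3.2 give the following.

**Theorem 3.3.** *For $X\subset\mathbb R^4$ with $|X|\le n$, an independent set of $\mathsf G_k(X)$ of size $|X|/n^{O(1/\log\log n)}$ can be computed in randomized polynomial time.*

## 4 Independent sets in five dimensions

For $d=5$ the right parts of the types can fill a surface, so they no longer admit a short tour. We show that the types that matter essentially do lie on curves.

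### 4.1 The algorithm

Fix $\theta\in(0,1]$. A type is *$\theta$-hard* if the constant rates $r_i(x)=\theta$ do not handle it. Greedily choose a maximal family $F$ of $\theta$-hard types that differ pairwise in every coordinate. Start from the constant rates, and add $7$ to $r_i(\sigma_i)$ for all $\sigma\in F$ and all $i$. Every $\theta$-hard type shares a coordinate with a member of $F$, so it now satisfies (3) with $x=\sigma_i$. The cost is $5\theta m+35|F|$.

**Proposition 4.1.** *For every $\theta$ there is an $n_0$ such that $|F|<\theta m$ whenever $n\ge n_0$.*

The proof occupies Sections 4.2–4.5.

### 4.2 Passing to the limit

Suppose the proposition fails for a sequence of instances with $m\to\infty$. Along a subsequence, the functions $\sigma\mapsto H(\lfloor m\sigma\rfloor)/m$ converge uniformly on $[0,1]^5$. We again call the limit $H$. It satisfies (2).

Put mass $1/m$ on $\sigma/m$ for each $\sigma\in F$. Along a further subsequence, these measures converge weakly to a measure $\nu$ of total mass at least $\theta$. From now on, a *type* is a point of the support of $\nu$ in the open cube, and flatness is meant with $\zeta=0$. The following properties pass to the limit.

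- **(L1)** Every coordinate marginal of $\nu$ is at most Lebesgue measure. In particular, the boundary of the cube is null.
- **(L2)** For a type $(p,s)$, every left vector has a zero defect given $s$, and every right vector has a zero defect given $p$.
- **(L3)** No two types have $p<p'$, and no two have $s<s'$.
- **(L4)** For a type $\sigma$, we have $H([i{:}x]\mid\sigma)\ge\theta(x-\sigma_i)$ for all $i$ and all $x\le1$.

We will prove that $\nu=0$, a contradiction. For a right vector $u$ and a number $w$, the vector $u+w$ has $w$ added to its three right entries.

The *time* of a type is $t=\sigma_1-\sigma_2$. By (L3), the left parts lie on a path $p(t)$, $t\in[-1,1]$, with $p_1$ nondecreasing, $p_2$ nonincreasing, and $\|p(t)-p(t')\|_1=|t-t'|$. By (L1), the time marginal of $\nu$ is at most Lebesgue measure. By (2), every function $t\mapsto H(u'\mid u,p(t))$ is $1$-Lipschitz.

For a type $\sigma=(p,s)$ of time $t$, a right vector $u$ and any time $t'$, we have
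$$\theta(u_i-s_i)\le\delta_i(u\mid p(t'))+\sum_{j\ne i}(u_j-s_j)_++|t-t'|.\tag{5}$$
Indeed, by (L4) the left side is at most $H([i{:}u_i]\mid\sigma)$. This is at most $\delta_i(u\mid p(t'))+H(u^{-i},p(t')\mid\sigma)$.

A right vector is *balanced at time $t$* if all three of its defects given $p(t)$ vanish. A type is *balanced* if its right part is balanced at its own time.

### 4.3 Types along a curve

**Lemma 4.2.** *Fix coordinates $i,j$ and a rectangle $Q$ as in Lemma 2.3. Let $\mathcal Y$ be a set of flat vectors on a rectifiable curve. Let $E$ be a Borel set of types such that each $\sigma\in E$ has $(\sigma_i,\sigma_j)$ in the interior of $Q$ and satisfies $\sigma\ge y$ for some $y\in\mathcal Y$. Then there are countably many chains whose union contains $(\sigma_i,\sigma_j)$ for $\nu$-almost every $\sigma\in E$.*

*Proof.* Each $\mu_y$ extends to a Borel measure on $Q$. Its support is a chain, by Lemma 2.3(B).

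Take a countable dense subset of $\mathcal Y$, and let $M$ be the least measure that dominates $\mu_y$ for all $y$ in this subset. Apply Lemma 2.3(C) to finite subsets, ordered along the curve. It shows that $M$ is finite. Also, $M$ is concentrated on the union $C$ of the countably many supports. By continuity, $\mu_y(A)\le M(A)$ for all rectangles $A$ and all $y\in\mathcal Y$.

Let $\sigma\in E$ and $q=(\sigma_i,\sigma_j)$. By Lemma 2.3(A), (2) and (L4), we have $M(q+[0,w]^2)\ge\theta w$ for all small $w$.

Let $O\supseteq Q\setminus C$ be open. Every such $q\notin C$ has a square of this form inside $O$. By Vitali's covering lemma, there are disjoint squares among these whose fivefold dilates cover all such $q$. By (L1), the types in question have measure at most $\sum5w\le5M(O)/\theta$. This can be made arbitrarily small. ∎

**Corollary 4.3.** *A Borel set of types whose right parts lie on a rectifiable curve is null.*

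*Proof.* Apply Lemma 4.2 to the left coordinates, taking $\mathcal Y$ to be the set of right parts. By (L3), the left parts on any one chain pairwise share a coordinate, so they lie on one axis-parallel line. Now use (L1). ∎

**Lemma 4.4.** *Almost every type is balanced.*

*Proof.* By symmetry, consider the types with $\delta_5(s\mid p)>0$. By continuity, they are covered by the countably many sets
$$E_u=\{\sigma:\ \sigma_3<u_3,\ \ \sigma_4<u_4,\ \ \sigma_5>u_5,\ \ \delta_5(u\mid p)>0\},$$
where $u$ is a rational right vector.

For $\sigma\in E_u$, put $y=p\vee[5{:}u_5]$. Lowering $u_3$ and $u_4$ keeps the fifth defect positive. So by (L2), $y$ is flat on $[0,u_3]\times[0,u_4]$. These vectors $y$ lie on a rectifiable curve, and $y\le\sigma$. By Lemma 4.2, we may restrict attention to types with $(\sigma_3,\sigma_4)$ on a single chain.

Only countably many axis-parallel lines contain two points of this chain. Discard the null set of types on these lines. Any two remaining pairs $(\sigma_3,\sigma_4)$ are equal or strictly ordered. By (L3), the vectors $(\sigma_3,\sigma_4,-\sigma_5)$ then form a chain, and Corollary 4.3 applies. ∎

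### 4.4 Balanced types

Put $\kappa=\theta/7$. A balanced type $(p,s)$ *spreads at scale $w$* in a set of coordinates if there is a vector $u$, balanced at the time of the type, with $s\le u\le s+w$ and $u_i\ge s_i+\kappa w$ for all $i$ in the set. The type is *spreading* if it spreads in all three right coordinates at arbitrarily small scales. These conditions define Borel sets.

**Lemma 4.5.** *A balanced type that is not spreading spreads in some fixed pair of coordinates at all sufficiently small scales.*

*Proof.* Fix a step $\eta>0$ and start from $u=s$. By (L2), some defect of $u+\eta$ given $p$ vanishes. Add $\eta$ to that entry of $u$, and repeat. Throughout, $H([i{:}u_i]\mid(u+\eta)^{-i},p)=0$ for every $i$, so all defects of $u$ are at most $2\eta$.

Let $\eta\to0$. By compactness, we get a continuous nondecreasing path of balanced vectors $u(w)$, defined for small $w$, with $\|u(w)-s\|_1=w$.

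Some entry of $u(w)-s$ is at least $w/3$. By (5), a second entry is at least $\theta w/6>\kappa w$. If the type is not spreading, then for each small $w$ exactly one entry is less than $\kappa w$. By continuity, it is always the same entry. ∎

**Lemma 4.6.** *Let $\sigma,\sigma'$ be balanced types of times $t,t'$, and put $\tau=|t-t'|$. Suppose some entry of $s'-s$ equals $\ell\ge3\tau/\theta$. If $u\le s+\theta\ell/3$ is balanced at time $t$, then $s'\ge u-\tau/\theta$.*

*Proof.* Apply (5) to $\sigma$ and the vector $s'$. It shows that a second entry of $s'-s$ is at least $\theta\ell/3$. So $s'\ge u$ in two coordinates. For the third coordinate, apply (5) to $\sigma'$ and the vector $u$. ∎

**Lemma 4.7.** *Almost every balanced type is spreading.*

*Proof.* By Lemma 4.5 and symmetry, it suffices to show that the following kind of set $E$ is null. Its types spread in coordinates $3,4$ at all scales up to $w_0$, and its diameter is less than $w_0$. Below, $C$ and $C'$ are large constants that depend only on $\theta$.

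We first claim that $|s_5-s'_5|\le C\tau$ for $\sigma,\sigma'\in E$, where $\tau=|t-t'|$. Let $\ell=\|s'-s\|_\infty$. We may assume that $\ell>C\tau$ and, by symmetry, that some entry of $s'-s$ equals $\ell$. Apply Lemma 4.6 to the vector $u$ that witnesses spreading of $\sigma$ at scale $\theta\ell/3$. It gives $s'_3>s_3$, $s'_4>s_4$ and $s'_5\ge s_5-\tau/\theta$. By (L3) we have $s'_5\le s_5$, and the claim follows.

Thus $s_5=f(t)$ on $E$ for a Lipschitz function $f$ on the line. The times where $f'$ does not exist form a null set. The times where $f'=0$ have a null image under $f$. By (L1), the types at both kinds of times are null. The other times split into countably many Borel sets, on each of which $f$ is strictly monotone. Restrict to one of them, and say that $f$ increases on it. The decreasing case is the same with $t$ replaced by $-t$.

Let $t<t'$. If $s'_3>s_3$, then $s'_4\le s_4$ by (L3), and (5) gives $s'_3-s_3\le C'\tau$. Likewise $s'_4-s_4\le C'\tau$. If $t=t'$, then (5) shows that $s$ and $s'$ are comparable. Hence the vectors $(C't-s_3,\ C't-s_4,\ t)$ form a chain. The right part $s$ is a Lipschitz function of this vector, so Corollary 4.3 applies. ∎

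### 4.5 Spreading types

Let $E_0$ be the set of spreading types. It contains at most one type of each time. Otherwise, Lemma 4.6 with $\tau=0$ would give $s'\ge u>s$, contradicting (L3).

The next lemma says that the entropies just ahead of a spreading type hardly change with time. For almost every $t$, the derivative
$$\partial(t,u)=\tfrac{d}{dt}H(u,p(t))$$
exists for all rational right vectors $u$. Call such times *regular*.

**Lemma 4.8.** *Let $(p,s)\in E_0$ have a regular time $t$, and let $\xi>0$. There is an $r>0$ such that $|\partial(t,u)-\partial(t,u')|\le\xi$ whenever $u,u'\le s+r$ are rational and each of them exceeds $s$ in at least two coordinates.*

*Proof.* By a diagonal argument, choose $t_l\to t$ such that, with $p_l=p(t_l)$, the limit
$$\lambda(u)=\lim_l\frac{H(p_l\mid p,u)+H(p\mid p_l,u)}{|t_l-t|}$$
exists for every rational $u$. By (2), $\lambda$ is nonincreasing and takes values in $[0,1]$. For $u\le u'$,
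$$H(u'\mid u,p)-H(u'\mid u,p_l)=\big[H(p_l\mid p,u)-H(p_l\mid p,u')\big]-\big[H(p\mid p_l,u)-H(p\mid p_l,u')\big],$$
and both brackets are nonnegative. Hence $|\partial(t,u')-\partial(t,u)|\le\lambda(u)-\lambda(u')$.

By monotonicity, $\lambda(u)$ converges as $u\to s$ with $u>s$. Comparing $u$ and $u'$ with their coordinatewise minimum proves the lemma when $u,u'>s$.

Now let $u\le s+r$ exceed $s$ in every right coordinate except $i$. Since the type is spreading, there is a balanced $v$ with $s<v\le s+r$ and $v^{-i}\le u$. Obtain $\bar u>s$ from $u$ by raising $u_i$ to a rational number in $(s_i,v_i]$. The nonnegative function $t'\mapsto H(\bar u\mid u,p(t'))$ vanishes at $t$, so its derivative vanishes there too. Thus $\partial(t,u)=\partial(t,\bar u)$, which reduces this case to the previous one. ∎

**Lemma 4.9.** $\nu(E_0)=0$.

*Proof.* Suppose not. We will place a barrier just ahead of one type, and show that it confines too many later types.

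*Constants.* Choose $\rho>0$ such that the time marginal of $\nu|_{E_0}$ has density at least $\rho$ on a set of positive measure. Put $\chi=\theta^2\kappa/152$. Then choose, in this order:

- a rational $\eta_0\in(0,1]$ with $3\eta_0/\rho\le\theta\kappa/8$;
- a number $K>120/(\theta\rho)$;
- a number $\xi\in(0,1/2]$ with $2\xi K\le\min(\chi\eta_0/2,\ \theta\kappa/8)$.

There are an $r>0$ and a compact set $E\subseteq E_0$ of positive measure and diameter less than $r/2$ with two properties. Lemma 4.8 holds with $\xi$ and $r$ throughout $E$, and the density is at least $\rho$ on the set $T$ of times of $E$. Each $t\in T$ has a unique type in $E_0$, whose right part we call $s(t)$. For every Borel set $T'\subseteq T$,
$$\nu\{\sigma\in E:\text{ its time is in }T'\}\ge\rho\,|T'|.\tag{6}$$

Let $t_0$ be a Lebesgue density point of $T$, with type $\sigma=(p,s)$. This type is spreading. So there are arbitrarily small rational $w$, with rational vectors $u^0$, such that $s+\kappa w/2\le u^0\le s+w$ and all defects of $u^0$ given $p$ are at most $\chi w$.

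Put $W=[t_0,t_0+Kw]$ and $\eta=\eta_0w$. Take $w$ so small that $|W\setminus T|\le\xi Kw$, that $20w/\theta<r/2$, and that $s+20w/\theta$ lies in the cube.

*The barrier.* Start from $u=u^0$. While some right index $i$ has $H([i{:}u_i+\eta]\mid u,p)<\chi\eta$, add $\eta$ to $u_i$. After $j$ steps, (L4) gives
$$\theta j\eta/3\le H(u\mid\sigma)\le3w+\chi j\eta ,$$
so $j\eta\le18w/\theta$. The process therefore stops, at a vector $u$ with $s+\kappa w/2\le u$ and $u+\eta\le s+20w/\theta$. For every right index $i$,
$$H([i{:}u_i+\eta]\mid u,p)\ge\chi\eta,\qquad\delta_i(u\mid p)\le\chi w+\chi j\eta\le\theta\kappa w/8 .\tag{7}$$

*The barrier holds.* Let $t_1$ be the first time in $T\cap W$ at which $s(t_1)\ge u$ in two coordinates. If there is no such time, let $t_1$ be the right end of $W$.

For $t\in T\cap[t_0,t_1)$, the vector $u$ exceeds $s(t)$ in at least two coordinates. By Lemma 4.8, the $1$-Lipschitz function $t\mapsto H([i{:}u_i+\eta]\mid u,p(t))$ has derivative at most $\xi$ in absolute value at these times. So on $[t_0,t_1]$ it changes by at most $2\xi Kw\le\chi\eta/2$. By (7), it stays positive. It follows that
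$$s(t)<u+\eta\qquad\text{for all }t\in T\cap[t_0,t_1).\tag{8}$$
Indeed, if $s_i(t)\ge u_i+\eta$, then the other two entries of $s(t)$ are below those of $u$. As $s(t)$ is balanced, this function would vanish at $t$.

By (6) and (L1), the times in $T$ at which $s_i(t)\in[u_i,u_i+\eta]$ for some $i$ have measure at most $3\eta/\rho$. At all other times of $T\cap[t_0,t_1)$ we have $u>s(t)$. There Lemma 4.8 applies to $u$ and $u^{-i}$, so it bounds the derivative of $\delta_i(u\mid p(t))$ by $\xi$. Therefore
$$\delta_i(u\mid p(t_1))\le\theta\kappa w/8+2\xi Kw+3\eta/\rho\le3\theta\kappa w/8 .$$

Suppose that $t_1\in T$ and $s(t_1)\ge u$ in two coordinates. By (5), the third entry of $s(t_1)$ is at least $u_i-3\kappa w/8>s_i$. Then $s(t_1)>s$, contradicting (L3). So there is no such time, and (8) holds up to the end of $W$.

*Counting.* By (8) and (L3), every type of $E$ with time in the interior of $W$ has $s_i(t)\in[s_i,\,s_i+20w/\theta]$ for some right index $i$. By (L1), these types have measure at most $60w/\theta$. By (6), their measure is at least $\rho Kw/2>60w/\theta$, a contradiction. ∎

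Lemmas 4.4, 4.7 and 4.9 show that $\nu=0$. This proves Proposition 4.1.

### 4.6 The result

Try $\theta=1,1/2,\dots,1/m$ and use the cheapest rates. By Proposition 4.1, their cost is $o(m)$. Lemmas 2.2 and 3.1 now give the following.

**Theorem 4.10.** *For $X\subset\mathbb R^5$ with $|X|\le n$, an independent set of $\mathsf G_k(X)$ of size $|X|/n^{o(1)}$ can be computed in randomized polynomial time.*

## 5 Applications

Write $\Phi_4=n^{O(1/\log\log n)}$ and $\Phi_5=n^{o(1)}$. Lemma 2.1, with Theorems 3.3 and 4.10, gives our main result.

**Theorem 5.1.** *Let $d\in\{4,5\}$. Given an instance of PackBoxesInPnts in $\mathbb R^d$ with $n$ boxes and arbitrary weights and capacities, one can compute in polynomial time a feasible solution of expected weight at least $\mathrm{opt}_{LP}/\Phi_d$.*

**Corollary 5.2.** *Packing $n$ weighted points into capacitated orthants in $\mathbb R^d$ has a $\Phi_d$-approximation for $d\in\{4,5\}$. Packing points into capacitated axis-parallel rectangles has a $\Phi_4$-approximation.*

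*Proof.* The relation $v\le z$ says both that $v$ is in the orthant below $z$, and that $z$ is in the orthant above $v$. So the roles of points and regions can be exchanged. For rectangles, map $(x,y)$ to $(x,-x,y,-y)$. ∎

**Corollary 5.3.** *Let $d\in\{4,5\}$. Every $n$-vertex graph of Dushnik–Miller dimension at most $d$ has chromatic number at most $\Phi_d$. Every set of $n$ points in general position in $\mathbb R^d$ has a conflict-free coloring for lower orthants with $\Phi_d$ colors.*

*Proof.* Repeatedly remove a large independent set of $\mathsf G_2$ of the remaining points, and give it a new color. This takes $O(\Phi_d\log n)$ rounds and gives a proper coloring. An orthant with at least two remaining points contains an edge of their graph $\mathsf G_2$. So, as in [ELRS], the last color in any orthant appears there only once. ∎

## 6 Hardness of approximation

We build a graph $\Gamma$ one digit level at a time, as Tomon [Tom] does in the plane, and then apply a standard product argument.

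The *letters* are the eight pairs $(a,b)\in\mathbb Z_4^2$ with $b\in\{a,a+1\}$. They are the edges of a bipartite $8$-cycle. The vertices of $\Gamma$ are the words $(a_1,b_1)\cdots(a_h,b_h)$. Two words are adjacent if, for some $i$, their $i$th letters are $(0,0)$ and $(2,2)$, and they have the same *context* $(a_1,\dots,a_{i-1};\,b_{i+1},\dots,b_h)$.

**Lemma 6.1.** *(A) The independence number satisfies $\alpha(\Gamma)\le8^h\cos^h(\pi/9)$.*

*(B) For every $N$, one can place $N$ copies of each word in $\mathbb R^3$ so that the bounding box of any two copies of adjacent words contains no third point.*

*Proof.* (A) View a word as a walk whose $i$th state is $(a_1,\dots,a_i,b_{i+1},\dots,b_h)\in\mathbb Z_4^h$. For each $i$ and each context, an independent set avoids one of the two special letters. Its size is therefore at most $\mathbf 1^{\mathsf T}A_h\cdots A_1\mathbf 1$, where $A_i$ is block diagonal with one block per context. Each block is the biadjacency matrix of a path on eight vertices, and so has norm $2\cos(\pi/9)$. Finally, $\|\mathbf 1\|^2=4^h$.

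(B) Define three coordinates by lexicographic orders.

- The coordinate $x$ orders by $(a_1,\dots,a_h)$, with $0\prec2\prec1\prec3$.
- The coordinate $z$ orders by $(a_1,\dots,a_h)$, with $3\prec1\prec0\prec2$.
- The coordinate $y$ orders by $(b_h,\dots,b_1)$, with $0\prec2\prec1\prec3$.

Break ties in $x$ by a fixed order on all copies, and ties in $z$ by its reverse.

Let $v,v'$ be adjacent at index $i$, with letters $(0,0)$ and $(2,2)$. Then $v<v'$. Any point $q$ in their bounding box has the same context and has $a_i,b_i\in\{0,2\}$. So its $i$th letter is special. By symmetry, say that it is $(0,0)$, and suppose that $q\ne v$.

If the $a$-strings of $q$ and $v$ differ, they first differ at an index larger than $i$. There the two words have the same $b$, so their values of $a$ are consecutive in $\mathbb Z_4$. The orders for $x$ and $z$ disagree on every such pair. If the $a$-strings are equal, the two tie-breaking rules disagree. In both cases $q$ is below $v$ in $x$ or in $z$, a contradiction. ∎

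**Theorem 6.2.** *For every $d\ge6$, it is NP-hard to approximate PackBoxesInPnts within a factor $n^{1/102}$, even with unit weights and capacities.*

*Proof.* For every $\varepsilon>0$, independent set in an $N$-vertex graph $G$ is NP-hard to approximate within $N^{1-\varepsilon}$ [Zuc]. Take the least $h$ with $\cos^h(\pi/9)\le N^{-3}$. The graph $\Gamma\times G$ joins $(v,j)$ and $(v',j')$ when $vv'$ is an edge of $\Gamma$ and $jj'$ is an edge of $G$. It has $n=8^hN=O(N^{101.3})$ vertices.

Place its vertices by Lemma 6.1(B), and map $(x,y,z)$ to $(x,y,z,-x,-y,-z)$. Use the orthant above each image, suitably truncated, as a box. For each edge, create a unit capacity point at the coordinatewise maximum of the two images. This point lies in exactly those two boxes. So the feasible packings are the independent sets of $\Gamma\times G$, and the optimum is at least $8^h\alpha(G)$.

Conversely, let $I$ be independent, with fibers $I_v=\{j:(v,j)\in I\}$. For an edge $jj'$ of $G$, the words $v$ with $j,j'\in I_v$ are independent in $\Gamma$. So the fibers that contain an edge have total size at most $N^3\alpha(\Gamma)\le8^h$. Some independent fiber therefore has size at least $|I|/8^h-1$. An $n^{1/102}$-approximation would thus approximate $\alpha(G)$ within $O(N^{0.994})$. For $d>6$, pad the coordinates. ∎

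## 7 Conclusions

Packing boxes into points has a subpolynomial approximation in dimension at most five, and is polynomially hard from dimension six on. Two quantitative questions remain. For $d=4$, the bounds given here place the integrality gap between $2^{\Omega(\sqrt{\log n})}$ and $n^{O(1/\log\log n)}$. For $d=5$ the algorithm is explicit, but our analysis uses compactness and gives no rate for the $o(1)$ term. We do not know whether the four-dimensional bound holds there.

## References

[AEGR] D. Ajwani, K. Elbassioni, S. Govindarajan and S. Ray. Conflict-free coloring for rectangle ranges using $O(n^{.382})$ colors. *Discrete Comput. Geom.* 48, 2012.

[ANSTV] N. Alon, I. Newman, A. Shen, G. Tardos and N. Vereshchagin. Partitioning multi-dimensional sets in a small number of "uniform" parts. *European J. Combin.* 28, 2007.

[Cha] T. M. Chan. Conflict-free coloring of points with respect to rectangles and approximation algorithms for discrete independent set. *Proc. SoCG*, 2012.

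[EHR] A. Ene, S. Har-Peled and B. Raichel. Geometric packing under non-uniform constraints. arXiv:1107.2949.

[ELRS] G. Even, Z. Lotker, D. Ron and S. Smorodinsky. Conflict-free colorings of simple geometric regions with applications to frequency assignment in cellular networks. *SIAM J. Comput.* 33, 2003.

[EMPR] K. Engel, T. Mitsis, C. Pelekis and C. Reiher. Projection inequalities for antichains. *Israel J. Math.* 238, 2020.

[Kel] C. Keller. Subpolynomial coloring of rectangle Delaunay graphs. arXiv:2612.09149.

[Sch] W. Schnyder. Planar graphs and poset dimension. *Order* 5, 1989.

[Tom] I. Tomon. Box-Delaunay graphs of large chromatic number. arXiv:2609.01439.

[TW] W. T. Trotter and R. Wang. Incidence posets and cover graphs. arXiv:1308.2471.

[Zuc] D. Zuckerman. Linear degree extractors and the inapproximability of Max Clique and Chromatic Number. *Theory of Computing* 3, 2007.
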